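# Flexibility does not imply the algebraic density property

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge4$ we construct a smooth flexible affine variety of dimension $n$ without the algebraic density property. We also prove that a smooth flexible affine variety of dimension at least $2$ has this property whenever its coordinate ring is integral over the algebra generated by the kernels of locally nilpotent derivations. This covers all flexible surfaces, proving a conjecture of Andrist, and all flexible $\mathrm{SL}_2$-varieties.

## 1. Introduction

Let $X$ be a smooth irreducible complex affine variety of dimension $n\ge2$. Write $\mathrm{Vec}(X)$ for its Lie algebra of algebraic vector fields, and $L(X)$ for the Lie subalgebra generated by the $\mathbb C$-complete ones. Following Varolin [Va], $X$ has the *algebraic density property* (ADP) if $L(X)=\mathrm{Vec}(X)$. This is the main route to the Andersén–Lempert approximation theorem on $X$.

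The variety $X$ is *flexible* if locally nilpotent derivations (LNDs) span every tangent space. Equivalently, the group $\mathrm{SAut}(X)$ generated by their flows acts transitively [AFKKZ, Theorem 0.1].

These two notions of a large automorphism group are compared in [Ku] and [AK]. The ADP does not imply flexibility, as $\mathrm{GL}_2$ shows. We consider the converse, which to our knowledge was open in every dimension $n\ge2$.

> **Problem.** Does every smooth flexible affine variety of dimension at least $2$ have the ADP?

### Previous results

A flexible variety has the ADP if it carries a compatible pair of vector fields (Kaliman–Kutzschebauch [KK1]) or a compatible tuple [AFHKS]. The answer is positive for flexible homogeneous spaces [KK3] and for vector bundles of positive rank over flexible varieties [AK]. If $X$ is flexible, then $X\times\mathbb C$ and $X\times\mathbb C^*$ have the ADP [HKR, Proposition 5.8].

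Andrist, Draisma, Freudenburg, Huang and Kutzschebauch [ADFHK] proved the ADP for flexible $\mathrm{SL}_2$-varieties whose coordinate ring has a highest weight vector of weight $1$ or $2$.

In dimension two, the ADP was known for several families of Gizatullin surfaces [KK2, Do1, AKP]. Andrist [An] proved the holomorphic density property for Gizatullin surfaces with reduced degenerate fibre. He conjectured that every Gizatullin surface with transitive algebraic automorphism group has the ADP. Even the holomorphic version was open [AK, §5].

The standard examples without the ADP, such as tori [A] and the surface $x+y+xyz=1$ [KK4], are not flexible.

### New results

The *Derksen algebra* $\mathrm{Dk}(X)\subset\mathbb C[X]$ is the subalgebra generated by the kernels of all nonzero LNDs.

**Theorem A.** *For every $n\ge4$ there is a smooth flexible hypersurface $X\subset \mathrm{SL}_2\times\mathbb C^{n-2}$, of dimension $n$, with the following properties.*

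1. *$X$ does not have the ADP. In fact, $L(X)$ is not dense in the space of holomorphic vector fields.*
2. *$X$ carries an algebraic volume form. For every such form, some divergence-free algebraic vector field is not in $L(X)$. Thus the algebraic volume density property also fails.*
3. *$\mathbb C[X]$ is not integral over $\mathrm{Dk}(X)$.*

Let $L_{\rm os}(X)\subset L(X)$ be the Lie algebra generated by the *overshears* $f\delta$, where $\delta$ is an LND and $\delta^2f=0$. These fields are complete [AK, §2].

**Theorem B.** *Suppose that LNDs span the tangent space at some point of $X$, and that $\mathbb C[X]$ is integral over $\mathrm{Dk}(X)$. Then $J\cdot\mathrm{Vec}(X)\subset L_{\rm os}(X)$ for a nonzero $\mathrm{Aut}(X)$-invariant ideal $J$. In particular, if $\mathrm{Aut}(X)$ is transitive, then $L_{\rm os}(X)=\mathrm{Vec}(X)$ and $X$ has the ADP.*

**Theorem C.**

1. *Every smooth flexible affine surface has the ADP, and Andrist's conjecture holds.*
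2. *A smooth Gizatullin surface has the ADP if and only if its complete algebraic vector fields have no common zero.*
3. *Every smooth flexible affine variety with a nontrivial $\mathrm{SL}_2$-action has the ADP.*

So the Problem has a positive answer for $n=2$ and a negative answer for every $n\ge4$. We do not settle $n=3$. We also do not decide whether the examples of Theorem A have the holomorphic density property, which allows transcendental complete fields.

### Method

The key idea of [ADFHK] is to show that $\mathbb C[X]$ is integral and birational over an algebra generated by kernels. That algebra then contains a nonzero conductor ideal. We apply this idea to all LNDs at once. Birationality becomes automatic, and a double-bracket identity removes the need for compatibility. Only integrality remains.

A counterexample must therefore have a valuation at infinity along which all kernels are bounded. We construct a divisor at infinity to which every complete algebraic vector field extends. Invariant divisors *inside* generically flexible varieties were found in [Ga, Ni], but those varieties are not flexible.

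## 2. Proof of Theorem B

Put $B=\mathbb C[X]$. We use the following standard facts about a nonzero LND $\delta$ [Fr, Chapter 1].

- Its kernel is algebraically closed in $B$ and has transcendence degree $n-1$. Hence of two distinct kernels neither contains the other.
- It has a *local slice*, that is, an element $s$ with $\delta s\ne0=\delta^2s$. For any local slice, $\mathrm{Frac}\,B=\mathrm{Frac}(\ker\delta)(s)$.

The next identity is a second-order variant of the bracket formula in [KK1].

**Lemma 2.1.** *For vector fields $\delta,\eta$ and functions $a,s$ with $\delta a=0$,*
$$[a\delta,[s\delta,\eta]]-[\delta,[as\delta,\eta]]=\delta(s)\,\eta(a)\,\delta .$$

*Proof.* Put $\theta=[s\delta,\eta]$. Then $\theta(a)=s\,\delta(\eta a)$ and $[as\delta,\eta]=a\theta-s\eta(a)\delta$. The two double brackets are therefore
$$a[\delta,\theta]-s\,\delta(\eta a)\,\delta\qquad\text{and}\qquad a[\delta,\theta]-\delta(s\,\eta a)\,\delta .$$
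Subtracting gives the identity. ∎

**Step 1: the conductor.** Since LNDs span a general tangent space, there are nonzero LNDs $\delta,\delta'$ with different kernels. Choose $f\in\ker\delta'\setminus\ker\delta$.

The algebra $\mathrm{Dk}(X)$ is invariant under automorphisms. It therefore contains $\exp(t\delta)f$ for all $t\in\mathbb C$, and hence all the $\delta^if$. One of these is a local slice of $\delta$. Thus $\mathrm{Frac}\,\mathrm{Dk}(X)=\mathrm{Frac}\,B$ (compare [Do2]).

By the integrality hypothesis, $B$ is finite and birational over a finitely generated subalgebra of $\mathrm{Dk}(X)$. Taking a common denominator of module generators, we obtain $c\ne0$ and nonzero LNDs $\delta_1,\dots,\delta_m$ with
$$cB\subset A_1A_2\cdots A_m,\qquad A_i=\ker\delta_i. \tag{1}$$
Here $A_1\cdots A_m$ denotes the linear span of products.

**Step 2: propagation.** Let $\delta$ be any nonzero LND. By lengthening the list, we may assume that $\delta_m=\delta$ and that $A_i\neq A_{i+1}$ for all $i$. We claim that there are nonzero $g_i\in B$ with
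$$g_i\,A_1\cdots A_i\,\delta_i\subset L_{\rm os}(X). \tag{2}$$

For $i=1$ take $g_1=1$. Given (2) for $i$, choose $a\in A_{i+1}\setminus A_i$ and a local slice $s_0$ of $\delta_{i+1}$. For $f\in A_1\cdots A_i$ and $f'\in A_{i+1}$, apply Lemma 2.1 to $\delta_{i+1}$ with $s=f's_0$ and $\eta=g_if\delta_i$. The four multiples of $\delta_{i+1}$ on the left side are overshears. Hence
$$g_i\,\delta_i(a)\,\delta_{i+1}(s_0)\,ff'\,\delta_{i+1}\in L_{\rm os}(X).$$
This proves (2) for $i+1$, with $g_{i+1}=g_i\delta_i(a)\delta_{i+1}(s_0)\ne0$.

By (1) and (2), $g_mcB\,\delta\subset L_{\rm os}(X)$.

**Step 3: conclusion.** Apply Step 2 to $n$ LNDs that are linearly independent over $\mathrm{Frac}\,B$. It follows that $L_{\rm os}(X)$ contains a $B$-submodule of $\mathrm{Vec}(X)$ of rank $n$. Therefore the ideal
$$J=\{f\in B: f\,\mathrm{Vec}(X)\subset L_{\rm os}(X)\}$$
is nonzero. It is $\mathrm{Aut}(X)$-invariant, so $J=B$ if $\mathrm{Aut}(X)$ is transitive. ∎

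## 3. Proof of Theorem C

**Lemma 3.1.** *Let $X$ be a smooth affine surface with nonzero LNDs $\delta_1,\delta_2$ whose kernels differ. Then $\mathbb C[X]$ is finite over $\mathbb C[\ker\delta_1,\ker\delta_2]$.*

*Proof.* By Zariski's finiteness theorem, $\ker\delta_i$ is the coordinate ring of a smooth affine curve. A general orbit of the other LND dominates this curve, so $\ker\delta_i=\mathbb C[f_i]$. A general fibre of $f_i$ is an affine line, on which $f_{3-i}$ is a nonconstant polynomial.

Choose a smooth projective completion of $X$ on which $f_1,f_2$ extend to morphisms to $\mathbb P^1$. Its boundary $\partial$ is a connected curve, since $X$ is affine. A general fibre of $f_i$ meets $\partial$ in exactly one point, and $f_{3-i}=\infty$ there. So $f_i$ is nonconstant on exactly one component $H_i$ of $\partial$, and $f_{3-i}\equiv\infty$ on $H_i$.

Suppose both functions are finite at a point of $\partial$. That point lies outside $H_1\cup H_2$. Join it to $H_1\cup H_2$ by a chain of other boundary components. Both functions are constant on the chain, so both are finite at a point of $H_1\cup H_2$. This is a contradiction.

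Hence $(f_1,f_2):X\to\mathbb C^2$ is proper, and therefore finite. ∎

A flexible surface satisfies the hypothesis of Lemma 3.1, so it has the ADP by Theorem B.

A *Gizatullin surface* is an affine surface that can be completed by a chain of smooth rational curves. The surface $\mathbb C\times\mathbb C^*$ has the ADP [KK1]. Every other smooth Gizatullin surface has two nonzero LNDs with different kernels, and has an $\mathrm{Aut}(X)$-orbit with finite complement [Gi, Du]. By Lemma 3.1, Theorem B applies to it, and the zero set of $J$ is finite. If $\mathrm{Aut}(X)$ is transitive, this set is empty. This proves part 1.

For part 2, a common zero of the complete fields is a zero of all of $L(X)$, so it excludes the ADP. Conversely, suppose there is no common zero. Put
$$J'=\{f:f\,\mathrm{Vec}(X)\subset L(X)\}\supset J.$$
The identity $\xi(f)\eta=[\xi,f\eta]-f[\xi,\eta]$ shows that the ideal $J'$ is stable under every $\xi\in L(X)$. Its zero set is thus a finite set invariant under the flows of all complete algebraic fields. It must be empty, so $X$ has the ADP.

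For part 3 we use [ADFHK, Theorem 4.3(a)]: if $D,U$ are the two standard LNDs of a nontrivial $\mathrm{SL}_2$-action, then $\mathbb C[X]$ is integral over $\mathbb C[\ker D,\ker U]$. Now apply Theorem B. ∎

## 4. The examples

### 4.1. An affine line bundle

Fix $n\ge4$. Let $V=\mathrm{SL}_2\times\mathbb C^{n-2}$, with coordinates
$$p,q,r,s\quad(ps-qr=1),\qquad z,\qquad y=(y_1,\dots,y_{n-3}).$$
Let $\mathbb C^*$ act on $V$ so that $p,q,y_i$ have weight $1$, $z$ has weight $0$, and $r,s$ have weight $-1$. A subscript $p$ or $q$ on a variety denotes the open set where that coordinate is nonzero.

Define the weight-one function
$$x=qz+pz^3+p^2r .$$
On $V_q$ define the weight-zero functions
$$e=\frac pq,\qquad h=\frac xq+e^2,\qquad g=h-eh^3+3e^2h^5,\qquad w=\frac{z-g}{e^3}. \tag{3}$$
The next lemma is the usual computation behind coordinates of Nagata type.

**Lemma 4.1.** *We have $q^{14}w\in\mathbb C[V]$, and*
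$$\mathbb C[V_p]=\mathbb C[p^{\pm1},q,x,y][z],\qquad \mathbb C[V_q]=\mathbb C[p,q^{\pm1},x,y][w].$$
*Thus $\rho=(p,q,x,y):V\to\mathbb C^n\setminus\{p=q=0\}$ is an $\mathbb A^1$-bundle, with transition formula $z=g+e^3w$.*

*Proof.* On $V_p$ we can solve for $r$ and $s$, which gives the first equality.

On $V_q$ put $\sigma=qs$. Substituting $r=(ps-1)/q$ gives $h=z+ez^3+e^3\sigma$. Expanding, we find $g\equiv z \pmod{e^3}$ in $\mathbb C[e,z,\sigma]$. So $w\in\mathbb C[e,z,\sigma]$, and its degree in $e$ is at most $14$. Hence $q^{14}w\in\mathbb C[V]$.

Conversely, $g+eg^3\equiv h\pmod{e^3}$ in $\mathbb C[e,h]$. So $z=g+e^3w$ and $\sigma=(h-z-ez^3)/e^3$ both lie in $\mathbb C[e,h,w]$. This gives the second equality. ∎

### 4.2. The hypersurface

Fix $d\ge\max(15,n+1)$ and put
$$\lambda=p^dxz+q^dy_1w\in\mathbb C[V].$$
This function has weight $d+1$. Let $\psi(p,q,x,y)$ be a general homogeneous form of degree $d$ in $n$ variables, and define
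$$X=\{\psi(p,q,x,y)=\lambda\}\subset V .$$
By "general" we mean the following two conditions.

- **(G1)** The differential of $\psi-\lambda$ vanishes nowhere on $X$.
- **(G2)** The restriction of $\psi$ to each nonzero coordinate subspace of $\mathbb C^n$ has no critical point other than the origin.

Condition (G2) holds for general $\psi$ by Bertini's theorem. For (G1), note that $\rho$ never takes the value $0$. So $\psi(\rho(m))=\lambda(m)$ defines a smooth hypersurface in the space of pairs $(m,\psi)$. Generic smoothness of its projection to the space of forms gives (G1).

### 4.3. Flexibility

**Lemma 4.2.** *At each point $m\in X$, at least one of the functions $p,q$ is nonzero and has nonzero differential on $T_mX$.*

*Proof.* The forms $dp,dq$ are everywhere independent on $V$. They cannot both vanish on the hyperplane $T_mX$, which settles the case $pq\neq0$.

Suppose $q(m)=0$, so that $p(m)\ne0$. Use the coordinates $p,q,x,y,z$ on $V_p$. On $\{q=0\}$ we have $\lambda=p^dxz$. If $dp$ vanishes on $T_mX$, then the derivatives of $\psi-\lambda$ with respect to $z$ and the $y_i$ vanish at $m$. This gives $x=0$, $\psi=0$ and $\partial\psi/\partial y_i=0$. Euler's identity then gives $\partial\psi/\partial p=0$. This contradicts (G2) for the subspace $\{q=x=0\}$.

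The case $p(m)=0$ is the same. Use $\lambda=q^dy_1w$ on $\{p=0\}$ and the subspace $\{p=y_1=0\}$. ∎

**Proposition 4.3.** *$X$ is irreducible and flexible.*

*Proof.* Put $\ell=p^{d+3}x+q^{d+3}y_1$. By the transition formula, the equation of $X$ reads
$$\ell z=p^3\psi+q^{d+3}y_1g\quad\text{on }V_p,\qquad \ell w=q^3\psi-p^dq^3xg\quad\text{on }V_q. \tag{4}$$
Note that $q^{12}g\in\mathbb C[p,q,x]$.

On $V_p$ we may replace the coordinate $x$ by $\ell$. Put $v=(q,y)\in\mathbb C^{n-2}$. Write the first right side in (4) as $F(p,v)+\ell F_1(p,\ell,v)$, and set $u=z-F_1$. Then
$$X_p=\{\ell u=F(p,v)\}\subset\mathbb C^*\times\mathbb C^{n}.$$
For each $c\ne0$ the polynomial $F(c,\cdot)$ is nonconstant. Indeed, its restriction to $q=0$ is $c^3\psi(c,0,0,y)$, which contains $y_1^d$ by (G2).

We use the standard LNDs of such a hypersurface (see [KZ]):
$$\delta_i=\ell\,\partial_{v_i}+F_{v_i}\partial_u,\qquad \delta_i'=u\,\partial_{v_i}+F_{v_i}\partial_\ell .$$
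They annihilate $p$. After multiplication by a high power of $p$, they become LNDs of $X$ with the same orbits in $X_p$.

The chart $X_q$ has the same description, with $q$ in place of $p$ and with $v=(p,x,y_2,\dots,y_{n-3})$.

*Points with $\ell\ne0$.* Let $c,c'\neq0$. The flows of the $\delta_i$ act transitively on $\{p=c,\ \ell=c'\}\cong\mathbb C^{n-2}$, and $q$ takes every value on this set. The same holds with $p$ and $q$ exchanged. Hence every point of $\{\ell=c'\}$ can be moved into $\{p=1,\ \ell=c'\}$. So each nonzero level set of $\ell$ lies in a single $\mathrm{SAut}(X)$-orbit.

*Points with $\ell=0$.* Such points exist, because $F(c,\cdot)$ has zeros. Let $m$ be one. By Lemma 4.2 and the symmetry of the two charts, we may assume that $p(m)\ne0$ and $dp|_{T_mX}\ne0$. Then some $F_{v_i}(m)$ is nonzero, or $u(m)\ne0$.

In the first case, $\ell$ is a nonconstant polynomial on the $\delta_i'$-orbit of $m$. In the second case, the flows of the $\delta'_i$ act transitively on $\{p=p(m),\ u=u(m)\}\cong\mathbb C^{n-2}$, on which $\ell=F/u$ is a nonconstant polynomial. Either way, the orbit of $m$ meets every level set of $\ell$.

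It follows that the flows of LNDs act transitively on $X$. So the smooth variety $X$ is connected, hence irreducible, and it is flexible. ∎

## 5. A degeneration

Consider the affine variety
$$\mathcal X=\{(m,\tau)\in V\times\mathbb C:\ \psi=\tau\lambda\},$$
and give $\tau$ weight $-1$. The fibre over $\tau=0$ is
$$X_0=\{\psi=0\}\subset V.$$
By Lemma 4.1 and (G2), $X_0$ is smooth and irreducible. Moreover, along $X_0$ the variety $\mathcal X$ is smooth and $\tau$ is a submersion.

Since $\psi$ and $\lambda$ have weights $d$ and $d+1$, the map
$$\mathcal X\setminus X_0\to X\times\mathbb C^*,\qquad (m,\tau)\mapsto(\tau\cdot m,\tau)$$
is an isomorphism. Through it, a function $f$ or a vector field $\xi$ on $X$ defines a $\mathbb C^*$-invariant function $\tilde f$ or vector field $\tilde\xi$ on $\mathcal X\setminus X_0$, with $\tilde\xi(\tau)=0$.

For nonzero algebraic $f$ and $\xi$, let $k(f),k(\xi)\in\mathbb Z$ be the pole orders of $\tilde f,\tilde\xi$ along $X_0$. Then
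$$k(f\xi)=k(f)+k(\xi),\qquad k(r)=1. \tag{5}$$
The second equality holds because $\tilde r=r/\tau$, and $r=(x-qz-pz^3)/p^2$ does not vanish identically on $X_0$.

Passing to leading terms is the method of Makar-Limanov and Derksen for LNDs [Fr]. It has also been used for semi-complete vector fields [Re]. Here it preserves completeness. We say that a vector field has *weight* $j$ if it raises the weights of homogeneous functions by $j$.

**Lemma 5.1.** *Let $\xi\ne0$ be a complete algebraic vector field on $X$, and let $k=k(\xi)$. Then $\eta=\tau^k\tilde\xi$ restricts to a nonzero complete vector field of weight $-k$ on $X_0$.*

*Proof.* The field $\eta$ is regular on $\mathcal X$, has weight $-k$ and annihilates $\tau$. So it is tangent to $X_0$, and its restriction is nonzero by the definition of $k$. It is complete on $\mathcal X\setminus X_0$, because on each fibre of $\tau$ it is a constant multiple of $\xi$.

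Embed $\mathcal X$ as a closed subvariety of some $\mathbb C^N$. For each coordinate function $f$, consider the series
$$\sum_{j\ge0}\frac{t^j}{j!}\,\eta^j(f).$$
On $\mathbb C\times(\mathcal X\setminus X_0)$ this is the Taylor series in $t$ of a component of the flow, so it converges locally uniformly there. Its terms are holomorphic on $\mathbb C\times\mathcal X$. By the maximum principle on small discs transverse to $X_0$, it converges locally uniformly on all of $\mathbb C\times\mathcal X$.

The flow thus extends to a holomorphic map $\phi:\mathbb C\times\mathcal X\to\mathbb C^N$. By continuity, $\phi$ takes values in $\mathcal X$ and satisfies $\partial_t\phi=\eta\circ\phi$. So $\eta$ is complete on $\mathcal X$, and hence on $X_0$. ∎

## 6. No complete fields of negative weight

**Proposition 6.1.** *A complete algebraic vector field on $X_0$ of weight $-k<0$ is zero.*

*Proof.* Let $\Gamma=\{\psi=0\}\subset\mathbb P^{n-1}$. It is smooth of dimension $n-2$, and its canonical bundle $\mathcal O_\Gamma(d-n)$ is ample. Let
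$$\pi=[p:q:x:y]:X_0\to\Gamma.$$
By Lemma 4.1, the maps $(\pi,p,z)$ and $(\pi,q,w)$ give isomorphisms
$$\pi^{-1}(\Gamma_p)\cong\Gamma_p\times\mathbb C^*\times\mathbb C,\qquad \pi^{-1}(\Gamma_q)\cong\Gamma_q\times\mathbb C^*\times\mathbb C. \tag{6}$$
These two open sets cover $X_0$. Suppose that $\eta\neq0$ is complete of weight $-k<0$, with flow $\phi_t$.

**Step 1: $\eta$ is tangent to the fibres of $\pi$.**

Let $\mathbb D$ be the unit disc. We use the following classical fact [Ko, Chapters 2 and 7]: if $M$ is a projective manifold of dimension $N$ with ample canonical bundle, then every holomorphic map $\mathbb C\times\mathbb D^{N-1}\to M$ has identically vanishing Jacobian.

Indeed, $M$ has a volume form with negative Ricci curvature. The equidimensional Schwarz lemma bounds its pullback to any polydisc by a fixed multiple of the Poincaré volume form. Letting the first radius tend to infinity gives the fact.

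Suppose $d\pi(\eta)\ne0$ at some point. Since $\pi$ is a submersion, we can choose a small polydisc $\iota:\mathbb D^{n-3}\to X_0$ centred there such that $(t,\omega)\mapsto\pi(\phi_t(\iota(\omega)))$ has nonzero Jacobian at the origin. This contradicts the fact above.

**Step 2: the form of $\eta$.**

In the first chart of (6), Step 1 and homogeneity give
$$\eta=p^{-k}\,(a\,p\,\partial_p+b\,\partial_z),\qquad a,b\in\mathbb C[\Gamma_p][z].$$
This field is complete on each fibre $\mathbb C^*\times\mathbb C$.

Suppose $b=0$. Then $\eta(p^k)=ka$ and $\eta(a)=0$, so $p^k\circ\phi_t=p^k+kat$. This never vanishes, which forces $a=0$. Hence $b\ne0$.

Take a fibre on which $b$ is not identically zero. For each root $z_1$ of $b$ on this fibre, the curve $\{z=z_1\}$ is invariant. Along a trajectory starting where $b\neq0$, the coordinate $z$ is therefore a nonconstant entire function that omits every root. By Picard's theorem, there is at most one distinct root. Consequently
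$$b=\beta\,(z-\zeta)^j,\qquad 0\ne\beta\in\mathbb C[\Gamma_p],\quad \zeta\in\mathbb C(\Gamma),\quad j\ge0 .$$
For $j>0$, the function $\zeta$ is rational because it is determined by the two top coefficients of $b$. For $j=0$ we take $\zeta=0$.

**Step 3: an upper bound for the poles of $\zeta$.**

Let $H=\Gamma\cap\{p=0\}$. By (G2), it is a smooth hypersurface of degree $d$ in $\mathbb P^{n-2}$. It is irreducible because $n\ge4$.

Let $\nu$ be the order of vanishing along the prime divisor $\pi^{-1}(H)$. On $\mathbb C(\Gamma)$ it equals the order along $H$, and $\nu(p)=\nu(e)=1$. In the second chart of (6), $w$ is a free coordinate and $z-\zeta=(g-\zeta)+e^3w$. Therefore
$$\mu:=\nu(z-\zeta)=\min\{\nu(g-\zeta),\,3\}.$$
Since $b=p^k\eta(z)$, with $\eta(z)$ regular on $X_0$ and $k>0$, we have
$$\nu(\beta)+j\mu=\nu(b)>0 .$$

Let $P$ be the polar divisor of $\zeta$ on $\Gamma$, with any multiple of $H$ omitted. Up to sign, $\beta$ and $\beta\zeta^j$ are coefficients of $b$, so they are regular on $\Gamma_p$. Hence $\operatorname{div}\beta\ge jP+\nu(\beta)H$. Taking degrees in $\mathbb P^{n-1}$ gives
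$$0\ \ge\ j\deg P+\nu(\beta)d\ >\ j(\deg P-\mu d).$$
Thus $j>0$ and
$$\deg P<\mu d. \tag{7}$$
In particular, $\mu\in\{1,2,3\}$. Since $g$ has no pole along $H$ and $\nu(g-\zeta)\ge1$, the function $\zeta$ has no pole along $H$ either. So $P$ is its full polar divisor.

**Step 4: a lower bound for the poles of $\zeta$.**

By (G2), $Z=\Gamma\cap\{p=q=0\}$ is a reduced divisor of degree $d$ on $H$. Let $W$ be a component of $Z$. The coordinate $x$ does not vanish identically on $W$. Otherwise $W$ would be the coordinate subspace $\{p=q=x=0\}$, whereas $\Gamma$ contains no coordinate point.

The local ring $\mathcal O=\mathcal O_{\Gamma,W}$ is regular of dimension two, with parameters $\bar p=p/x$ and $\bar q=q/x$. By (3), $e=\bar p/\bar q$ and $h=1/\bar q+e^2$. So
$$g\equiv\frac1{\bar q}-\frac{\bar p}{\bar q^{\,4}}\pmod{\bar p^{\,2}\,\mathcal O_{(\bar p)}} .$$

Write $\zeta=\alpha/\gamma$ with $\alpha,\gamma$ coprime in the factorial ring $\mathcal O$. Then $\gamma$ is a local equation of $P$. Since $\nu(\zeta-g)\ge1$, we have
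$$\bar q\alpha-\gamma=\bar p\,\theta\qquad\text{for some }\theta\in\mathcal O.$$
Hence $\gamma\in(\bar p,\bar q)$. If $\mu\ge2$, then $\bar p^{\,2}$ also divides
$$\bar q^{\,4}\alpha-\bar q^{\,3}\gamma+\bar p\gamma=\bar p\,(\bar q^{\,3}\theta+\gamma),$$
so $\gamma\in(\bar p,\bar q^{\,3})$.

In all cases $\gamma\in(\bar p,\bar q^{\,\mu})$. This holds for every component $W$, so the effective divisor $P|_H$ satisfies $P|_H\ge\mu Z$. As $H$ is a hyperplane section,
$$\deg P=\deg(P|_H)\ge\mu d .$$
This contradicts (7). ∎

## 7. Proof of Theorem A

The hypersurface $X$ is smooth by (G1) and flexible by Proposition 4.3. Lemma 5.1 and Proposition 6.1 show that
$$k(\xi)\le0\quad\text{for every nonzero complete algebraic vector field }\xi\text{ on }X. \tag{8}$$

**Part 1.** Let $\mathfrak b$ be the set of holomorphic vector fields $\xi$ on $X$ for which $\tilde\xi$ extends holomorphically to $\mathcal X$. It is a Lie subalgebra. By the maximum principle, it is closed under locally uniform convergence. By (8), it contains $L(X)$.

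For any nonzero $\xi\in\mathrm{Vec}(X)$, (5) gives $k(r^N\xi)>0$ for large $N$. Then $r^N\xi\notin\mathfrak b$, so $r^N\xi$ is not in the closure of $L(X)$.

**Part 2.** The canonical bundle of $V$ is trivial, and $X$ is cut out by one equation. So $X$ has an algebraic volume form by adjunction. Let $\omega$ be any such form.

The function $r$ is nonconstant on $X$ by (5). We can therefore choose $f_2,\dots,f_{n-1}\in\mathbb C[X]$ such that
$$\iota_\xi\omega=dr\wedge df_2\wedge\dots\wedge df_{n-1}$$
defines a nonzero vector field $\xi$. Each form $r^N\iota_\xi\omega$ is closed, so $r^N\xi$ is divergence-free. For large $N$ this field is not in $L(X)$, by the proof of part 1.

**Part 3.** Let $\delta$ be a nonzero LND, and let $0\ne f\in\ker\delta$. Every $f^N\delta$ is complete, so (5) and (8) force $k(f)\le0$. Thus $\mathrm{Dk}(X)$ lies in the valuation ring $\{k\le0\}\cup\{0\}$ of $\mathbb C(X)$. Since $k(r)=1$, the function $r$ is not integral over $\mathrm{Dk}(X)$. ∎
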